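\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\on}{\operatorname}
\newcommand{\ol}{\overline}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BD}{\mathbb{D}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\RG}{R\Gamma}
\newcommand{\wt}{\on{wt}}
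\newcommand{\sHom}{\mathcal{H}om}

\begin{document}

\title[Modules of covariants]{Cohen--Macaulay modules of covariants in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Van den Bergh's theorem on Cohen--Macaulay modules of covariants to all characteristics, for tilting
modules and representations whose coordinate ring has a good filtration. We deduce it from a duality theorem for
reductive groups acting on smooth affine varieties.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

\ssec{Modules of covariants}

\sssec{}  \label{sss:Sigma}

Let $G$ be a connected reductive group over an algebraically closed field $k$, and let $X$ and $U$ be
finite-dimensional representations of $G$. The equivariant polynomial maps $X\to U$ form the
\emph{module of covariants}
$$M(U):=(U\otimes k[X])^G$$
over the ring $R:=k[X]^G$.

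In characteristic $0$ the ring $R$ is Cohen--Macaulay \cite{HR}, but $M(U)$ usually is not. Stanley conjectured
that $M(U)$ is Cohen--Macaulay if the weights of $U$ are small compared to those of $X$, and proved this for tori
\cite{St1,St2}. The basic general result is due to Van den Bergh \cite{V2}. Let $\beta_j$ be the weights of $X^*$,
listed with multiplicities, and let $\Sigma$ be the interior of the polytope
$$\Bigl\{\sum a_j\beta_j \ :\ 0\leq a_j\leq 1\Bigr\}.$$
Suppose that $\on{char}k=0$, that $X$ has a stable point, and that $U$ is irreducible with highest weight $\chi$.
The theorem says that $M(U)$ is Cohen--Macaulay whenever
\begin{equation} \label{e:critical}
\chi+2\rho\in \Sigma.
\end{equation}
It underlies the construction of non-commutative crepant resolutions in \cite{SV}.

\sssec{}

What becomes of this theorem in characteristic $p$? Two adjustments are called for.

First, $R$ itself can fail to be Cohen--Macaulay \cite{Kemper}. The usual remedy is to assume that $k[X]$ has a
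\emph{good filtration}. Under this assumption Hashimoto proved that $R$ is strongly $F$-regular, and hence
Cohen--Macaulay \cite{Ha}.

Second, there are several natural representations with highest weight $\chi$. Raedschelders, \v{S}penko and
Van den Bergh take up the question in \cite[Appendix A]{RSV}. For $SL_2$ acting on copies of its standard
representation, they prove the expected statement for the \emph{tilting} module $T(\chi)$, and show that it fails
for the dual Weyl module.

The problem is therefore whether \eqref{e:critical} makes $M(T(\chi))$ Cohen--Macaulay whenever $k[X]$ has a good
filtration. To our knowledge this was open outside special families. The proof in \cite{V2} uses the exactness of
the functor of invariants, and reduction modulo $p$ reaches only unspecified large primes.

\ssec{Main results}

\sssec{}

We show that the answer is affirmative for every $G$ and every $p$ (Theorem \ref{t:tilting}).

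More generally, let $X$ be any smooth affine $G$-variety such that $k[X]$ has finite good filtration dimension.
We prove that for an equivariant vector bundle $\CE$ with small weights, the derived invariants of $\CE$ and of
$\CE^\vee\otimes\omega_X$ are Grothendieck dual to one another (Theorem \ref{t:duality}). This also explains the
failure for dual Weyl modules: it is measured by the higher cohomology of the dual bundle.

Our smallness condition is Van den Bergh's. We do not treat the wider range of weights in Stanley's original conjecture.

\sssec{}

In characteristic $p$ the standard parametrization of an unstable stratum in geometric invariant theory can be
inseparable. We prove that this never happens when the good filtration dimension is finite (Theorem \ref{t:strata}).

\sssec{}

Since no prime is excluded, the results can be used over $\BZ$. As an application, we show that every
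module-finite associative algebra over a commutative ring is a quotient of an algebra that is free of
finite rank (Theorem \ref{t:free}).

\sssec{Methods}

The functor of $G$-invariants has unbounded cohomological amplitude, and we do not construct a duality formalism
for it. Instead, we replace $X$ by the semistable locus in $X\times G/B$ for a generic polarization. The bound on
cohomology supplied by our hypothesis forces the stabilizers there to be diagonalizable, so that ordinary
Grothendieck duality applies.

It remains to see that the unstable strata contribute nothing. For this we use the weight argument of Teleman
\cite{Te} (see also \cite{HL}), which needs the separability of the strata. We obtain the latter by adjoining one
more flag variety, which turns an unstable point into a semistable one. This is a form of the shifting trick from
the theory of moment polytopes, cf.\ Mumford's appendix to \cite{Ne}. Teleman discusses characteristic $p$ in
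\cite[Sect.~10]{Te}, with a linear reductivity hypothesis; we make no such assumption on the stabilizers in $X$.

\ssec{Organization of the paper}

Sect.~\ref{s:defn} contains the definitions, and Sect.~\ref{s:results} the precise statements.
Stabilizers are studied in Sect.~\ref{s:stab} and unstable strata in Sect.~\ref{s:strata}.
The duality theorem and its consequences are proved in Sect.~\ref{s:duality}. Sect.~\ref{s:free} deals with finite algebras.

\ssec{Conventions}

\sssec{}

The field $k$ is algebraically closed, of any characteristic. Points are $k$-points, while stabilizers are
\emph{scheme-theoretic}. We fix a maximal torus and a Borel subgroup $T\subset B\subset G$, and write $\fg$ for the
Lie algebra of $G$ and $2\rho$ for the sum of the positive roots. All modules over algebraic groups are rational.

For an equivariant sheaf $\CF$ on an $H$-variety $Z$, we write
$$\RG(Z/H,\CF)=\RG(H,\RG(Z,\CF))$$
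for its cohomology on the quotient stack.

\sssec{}

Let $\lambda:\BG_m\to G$ be a cocharacter. We denote by $P(\lambda)$ the parabolic subgroup with Lie algebra
$\fg^{\geq 0}$. If $\BG_m$ acts on a finite-dimensional space $W$ via $\lambda$, then $\wt^+(W)$ is the sum of its
positive weights, and $\wt^-(W)$ is the sum of the absolute values of its negative weights. Note that
$\wt^+(\fg)=\wt^-(\fg)$.

\section{Good filtrations, small bundles and instability}  \label{s:defn}

\ssec{Good filtrations}

\sssec{}

A \emph{good filtration} of a $G$-module is an exhaustive increasing filtration whose subquotients are dual Weyl
modules $\nabla(\mu)$. A finite-dimensional $U$ is \emph{tilting} if $U$ and $U^*$ both have good filtrations.
We write $T(\chi)$ for the indecomposable tilting module with highest weight $\chi$.

We use three standard facts, see \cite[II.4.13, II.4.20, II.4.21]{Ja}. A module with a good filtration has no higher
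cohomology. The $G\times G$-module $k[G]$ has a good filtration. Finally, the class of modules with a good
filtration is closed under tensor products (Donkin, Mathieu).

\sssec{}

Following \cite{FP}, a $G$-module $W$ has \emph{good filtration dimension} $\leq s$ if
$$H^i(G,W\otimes\nabla(\mu))=0 \quad\text{for all } i>s \text{ and all dominant }\mu.$$
By the tensor product theorem, this property survives tensoring with a module that has a good filtration.
It holds with $s=0$ if $W$ has a good filtration, and so for every $W$ in characteristic $0$.

\ssec{Small bundles}

\sssec{}

Let $Z$ be a smooth $G$-variety. For a cocharacter $\lambda$ and a point $z$ fixed by it, set
$$\eta(z,\lambda):=\wt^-(T_zZ)-\wt^-(\fg).$$

\begin{defn}
An equivariant vector bundle $\CE$ on $Z$ is \emph{small} if, for every non-trivial $\lambda$ and every
$z\in Z^\lambda$, all weights of $\lambda$ on the fiber $\CE_z$ are strictly less than $\eta(z,\lambda)$.
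\end{defn}

\begin{lem} \label{l:small}
Let $\CE$ be small.

\smallskip

\noindent{\em(a)} The bundle $\CE^\vee\otimes\omega_Z$ is small.

\smallskip

\noindent{\em(b)} For any smooth $G$-variety $Z'$, the pullback of $\CE$ to $Z\times Z'$ is small.
\end{lem}

\begin{proof}
Let $a$ be a weight of $\lambda$ on $\CE_z$. Smallness for $-\lambda$ gives $-a<\wt^+(T_zZ)-\wt^+(\fg)$. Hence the
corresponding weight $-a-\wt^+(T_zZ)+\wt^-(T_zZ)$ of $\CE^\vee\otimes\omega_Z$ is less than $\eta(z,\lambda)$.
Point (b) holds because adding a factor cannot decrease $\eta$.
\end{proof}

\ssec{Instability}

\sssec{}

A \emph{polarized $G$-variety} is a $G$-variety $Z$, projective over an affine $G$-variety, together with an ample
equivariant line bundle $\CL$. We call it \emph{bounded} if $\bigoplus_{n\geq 0}\Gamma(Z,\CL^n)$ has finite good
filtration dimension. A point is \emph{semistable} if some invariant section of a positive power of $\CL$ does not
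vanish there, and \emph{unstable} otherwise.

These notions allow us to replace $\CL$ by a power. So we can assume that $Z$ is closed in $W_0\times\BP(W_1)$ and
$\CL=\CO(1)$, where $W_0,W_1$ are representations and $\BP(W_1)$ is the space of lines.

\sssec{}

Let $z=(w_0,[w_1])$. If $\lim_{t\to 0}\lambda(t)w_0$ exists, let $m(z,\lambda)$ be the lowest weight of $\lambda$
occurring in $w_1$. Otherwise set $m(z,\lambda)=-\infty$. This function is additive on products of polarized
varieties. It does not change if we translate $z$, or conjugate $\lambda$, by an element of $P(\lambda)$. For
commuting cocharacters we have
\begin{equation} \label{e:concave}
m(z,\lambda+\nu)\geq m(z,\lambda)+m(z,\nu).
\end{equation}

\sssec{}  \label{sss:Kempf}

Fix an integral, positive definite, Weyl-invariant form $(\,,)$ on the cocharacters of $T$. It defines such a form on
every maximal torus, and a length $|\lambda|$.

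We recall Kempf's theorem \cite[Theorems 1.4 and 3.4]{Kempf}, applied to $W_0\times 0\subset W_0\times W_1$.
A point $z$ is unstable if and only if $m(z,\lambda)>0$ for some $\lambda$. In this case $m(z,\lambda)/|\lambda|$
attains a maximum, and the cocharacters attaining it are called \emph{optimal}. The indivisible optimal cocharacters
all define the same parabolic subgroup. They form one conjugacy class in it, and each of its maximal tori contains
exactly one of them.

For an indivisible $\lambda$ and $c>0$, set
$$Y_{\lambda,c}:=\{z\in Z\ :\ \lambda \text{ is optimal for } z,\ m(z,\lambda)=c\},\qquad
S_{\lambda,c}:=G\cdot Y_{\lambda,c}.$$
The non-empty $S_{\lambda,c}$ are the \emph{unstable strata} of Hesselink, Kirwan and Ness \cite{He,Ki,Ne}.

\section{Statements of the results}  \label{s:results}

\ssec{Duality}

\sssec{}

Let $X$ be a smooth connected affine $G$-variety. Put $R=k[X]^G$ and $d=\dim X-\dim G$. Let $\omega^\bullet_R$ be
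the dualizing complex of $R$, normalized as the $!$-pullback of $k$, and set
$\BD:=\on{RHom}_R(-,\omega_R^\bullet)$. Our main result, proved in Sect.~\ref{ss:end}, is the following.

\begin{thm} \label{t:duality}
Suppose that $k[X]$ has finite good filtration dimension, and let $\CE$ be a small bundle on $X$. Then
$\RG(X/G,\CE)$ is a bounded complex with finitely generated cohomology over $R$, and
$$\BD\bigl(\RG(X/G,\CE)\bigr)\simeq \RG(X/G,\CE^\vee\otimes\omega_X)[d].$$
\end{thm}

\sssec{}

The next two statements are derived from it in Sect.~\ref{ss:CM}.

\begin{thm} \label{t:tilting}
Let $X$ be a representation such that $k[X]$ has a good filtration, and let $\chi$ be a dominant weight with
$\chi+2\rho\in\Sigma$. Then $M(T(\chi))$, if non-zero, is a maximal Cohen--Macaulay $R$-module, and in that case
$$\on{Hom}_R\bigl(M(T(\chi)),\omega_R\bigr)\simeq M\bigl(T(\chi)^*\otimes\det X^*\bigr).$$
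\end{thm}

\begin{cor} \label{c:character}
Let $G$ be semisimple, acting on $G^r$, $r\geq 2$, by simultaneous conjugation. Then $k[G^r]^G$ is Gorenstein,
with free canonical module.
\end{cor}

For $\chi=0$, the formula in Theorem \ref{t:tilting} is a counterpart of Knop's description \cite{Kn} of $\omega_R$
in characteristic $0$.

\ssec{Unstable strata}

The main geometric input, proved in Sect.~\ref{ss:separable}, is:

\begin{thm} \label{t:strata}
Let $(Z,\CL)$ be a smooth bounded polarized $G$-variety. Then the map
$$G\times^{P(\lambda)}Y_{\lambda,c}\to Z$$
is a locally closed embedding. In particular, every unstable stratum is smooth.
\end{thm}

\begin{rem}
Neither Theorem \ref{t:duality} nor Theorem \ref{t:strata} holds without the hypothesis on the good filtration
dimension. Let $V$ be the Frobenius twist of the standard representation of $SL_2$. For $Z=\BP(V)$, the map in
Theorem \ref{t:strata} is the Frobenius of $\BP^1$. For $X=V^{\oplus 3}$ the bundle $\CO_X$ is small. However,
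after inverting a minor, $\RG(X/G,\CO_X)$ contains the cohomology of the Frobenius kernel as a summand, and so is unbounded.
\end{rem}

\ssec{Finite algebras}

Algebras are associative and unital. In Sect.~\ref{s:free} we establish:

\begin{thm} \label{t:free}
For every $n$ there is an integer $N(n)$ with the following property. Let $K$ be a commutative ring, and let $A$ be a
$K$-algebra generated by $n$ elements as a module. Then $A$ is a quotient of a $K$-algebra that is free of rank
$N(n)$ as a module.
\end{thm}

For commutative $A$ this is elementary, since one can impose a monic equation on each generator of a polynomial ring.
We know of no earlier reference for the general case.

\section{Stabilizers of semistable points}  \label{s:stab}

\ssec{A key proposition}

The hypothesis on the good filtration dimension is used only through the following statement.

\begin{prop} \label{p:key}
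Let $(Z,\CL)$ be a bounded polarized $G$-variety. Let $Q\subset G$ be a parabolic subgroup with unipotent radical $N$,
and let $\CM$ be an ample equivariant line bundle on $G/Q$. If $(z,eQ)\in Z\times G/Q$ is semistable for
$\CL\boxtimes\CM$, then the stabilizer $N_z$ is trivial.
\end{prop}

\ssec{Proof of Proposition \ref{p:key}}

Let $s$ bound the good filtration dimension of $\bigoplus\Gamma(Z,\CL^n)$. In characteristic $0$ we take $s=0$.

\sssec{Step 1}

Choose an invariant section $f$ of $(\CL\boxtimes\CM)^a$, $a>0$, that does not vanish at $(z,eQ)$. The locus
$\Omega=\{f\neq 0\}$ is affine. It equals $G\times^Q\Omega_0$, where $\Omega_0\subset Z$ is a $Q$-stable affine open
subset containing $z$. Put $A=k[\Omega_0]$ and $L=Q/N$.

Let $W$ be a dual Weyl module for $L$, and $\CV$ the associated bundle on $G/Q$. Since $\Omega_0/Q=\Omega/G$, we have
$$H^i(Q,A\otimes W)\simeq H^i(G,\Gamma(\Omega,\CV))\simeq
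\underset{n}{\on{colim}}\ H^i\bigl(G,\Gamma(Z,\CL^{an})\otimes\Gamma(G/Q,\CV\otimes\CM^{an})\bigr),$$
where the transition maps are given by $f$. By transitivity of induction, the last tensor factor is induced from a
character of a Borel subgroup. So it is either zero or a dual Weyl module for $G$. Thus
$H^i(Q,A\otimes W)=0$ for $i>s$.

\sssec{Step 2}

Recall that if $H'\subset H''$ is a subgroup scheme with $H''/H'$ affine, and $A$ is an $H''$-module, then
$H^i(H',A)\simeq H^i(H'',A\otimes k[H''/H'])$, see \cite[I.3.6, I.4.6, I.5.13]{Ja}.

The $L$-module $k[L]$ has a good filtration. Hence Step 1 gives
$$H^i(N,A)\simeq H^i(Q,A\otimes k[L])=0,\qquad i>s.$$
Every $N$-module is a union of iterated extensions of the trivial one. It follows that for any $H\subset N$ with
$N/H$ affine,
$$H^i(H,A)\simeq H^i(N,A\otimes k[N/H])=0,\qquad i>s.$$

\sssec{Step 3}

If, in addition, $H$ fixes $z$, then evaluation at $z$ splits the inclusion of $H$-modules $k\subset A$. Therefore
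$H^i(H,k)=0$ for $i>s$.

Suppose that $N_z\neq 1$. In characteristic $0$ take $H=N_z$. Then $N/H$ is an affine space and
$H^1(H,k)=\on{Hom}(H,\BG_a)\neq 0$, a contradiction.

In characteristic $p$ take $H=N_z$ if this group scheme is finite, and its Frobenius kernel otherwise. Then $H$ is
finite, so $N/H$ is affine. As $H$ is unipotent and non-trivial, $k[H]^*$ is a local self-injective algebra different
from $k$. Hence $H^i(H,k)\neq 0$ for all $i\geq 0$, again a contradiction. \qed

\section{The unstable strata}  \label{s:strata}

In this section $(Z,\CL)$ is a smooth polarized $G$-variety.

\ssec{Recollections}

The material of this subsection is standard \cite{He,Ki,Ne,RR}. We include the arguments in order to separate
what holds in all characteristics from what does not.

\sssec{}

By Sect.~\ref{sss:Kempf}, the strata are disjoint. There are finitely many of them: if $\lambda$ lies in $T$, the pair
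$(\lambda,c)$ is determined by the sets of $T$-weights occurring in $w_0$ and $w_1$. List the strata so that
$c/|\lambda|$ is non-increasing.

Fix one of them, and write $S=S_{\lambda,c}$, $Y=Y_{\lambda,c}$, $P=P(\lambda)$ and $F=Y\cap Z^\lambda$. Let
$Z'\subset Z$ be the complement of the strata that precede $S$.

\begin{lem} \label{l:strata} \hfill

\smallskip

\noindent{\em(a)} The set $Z'$ is open, $Y$ is closed in it, and the map $\sigma:G\times^PY\to Z'$ is proper and
injective on points, with image $S$.

\smallskip

\noindent{\em(b)} The formula $\pi(z)=\lim_{t\to0}\lambda(t)z$ defines an affine morphism $Y\to F$. The variety $Y$
is smooth, and $T_zY=(T_zZ)^{\geq 0}$ for $z\in F$.
\end{lem}

\begin{proof}
By induction on the list, we may assume that $Z'$ is open. The set $\{m(-,\lambda)\geq c\}$ is closed and $P$-stable,
and its points outside $Y$ belong to earlier strata. So it meets $Z'$ exactly in $Y$. Hence $\sigma$ is proper and
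$S$ is closed in $Z'$. If $y$ and $gy$ both lie in $Y$, then $g$ normalizes $P$ by Kempf's theorem, so $g\in P$.
This proves (a).

On the locally closed set $\{m(-,\lambda)=c\}$ the map $\pi$ is a linear projection, and so an affine morphism onto
the fixed locus of this set. We claim that $Y=\pi^{-1}(F)$. If $\pi(z)\in F$, then $z\in Z'$ because $Z'$ is open and
invariant, and so $z\in Y$.

Conversely, let $z\in Y$, and let $\nu$ be optimal for $z_0=\pi(z)$. As $\lambda$ fixes $z_0$, it lies in $P(\nu)$.
So we can choose $\nu$ commuting with $\lambda$. For $n\gg0$,
$$nc+m(z_0,\nu)=m(z,n\lambda+\nu)\leq \frac{c}{|\lambda|}\,|n\lambda+\nu|\leq nc+\frac{c}{|\lambda|}\,|\nu|.$$
Thus $\lambda$ is optimal for $z_0$, and the claim follows. Since $F$ is open in $Z^\lambda$, the remaining
assertions follow from the theorem of Bia\l{}ynicki-Birula \cite{BB}.
\end{proof}

\ssec{Separability: proof of Theorem \ref{t:strata}}  \label{ss:separable}

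Set $P^-=P(-\lambda)$.

\begin{lem} \label{l:shift}
Let $z\in F$. There exist $a>0$ and an ample equivariant line bundle $\CM$ on $G/P^-$ such that $(z,eP^-)$ is
semistable for $\CL^a\boxtimes\CM$.
\end{lem}

\begin{proof}
We may assume that $\lambda$ lies in $T$. Replacing $\CL$ by a power and $\lambda$ by a multiple, we arrange that
$m(z,\lambda)=|\lambda|^2$.

Let $\xi$ be the character $(\lambda,-)$ of $T$. For a root $\alpha$, the numbers $\langle\xi,\alpha^\vee\rangle$
and $\langle\alpha,\lambda\rangle$ have the same sign. Let $W$ be the simple $G$-module with extreme weight $\xi$.
Choose $v\in W$ and $v^*\in W^*$ of weights $\xi$ and $-\xi$, with $\langle v^*,v\rangle=1$. The reduced stabilizers
of the lines $[v]$ and $[v^*]$ are $P$ and $P^-$. The pullback $\CM$ of $\CO(1)$ along the resulting finite map
$G/P^-\to\BP(W^*)$ is ample.

Let $\nu$ be any cocharacter. Since $v$ and $v^*$ pair non-trivially,
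$$m([v],\nu)+m([v^*],\nu)\leq 0.$$
So it is enough to prove that $m(z,\nu)\leq m([v],\nu)$.

The intersection $P\cap P(\nu)$ contains a maximal torus $T'=uTu^{-1}$, with $u\in P$. After conjugating by
$P(\nu)$, we may assume that $\nu$ lies in $T'$. Put $\lambda'=u\lambda u^{-1}$. Then
$m(z,\lambda')=|\lambda|^2$ and $m([v],\nu)=(\lambda',\nu)$. By \eqref{e:concave} and optimality,
$$n|\lambda|^2+m(z,\nu)\leq m(z,n\lambda'+\nu)\leq|\lambda|\cdot|n\lambda'+\nu|=n|\lambda|^2+(\lambda',\nu)+O(1/n).$$
Now let $n\to\infty$.
\end{proof}

\sssec{}

Assume that $(Z,\CL)$ is bounded. We show that $\sigma$ is a closed embedding. By Lemma \ref{l:strata}(a), it
suffices to check that its differential is injective everywhere.

The locus where this fails is closed and $G$-stable. If it is non-empty, it contains a point $[e,y]$, and hence
also $[e,z]$ for $z=\pi(y)\in F$. At this point the differential is
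$$\fg^{<0}\oplus(T_zZ)^{\geq0}\to T_zZ.$$
It respects weights, so its kernel is that of $\fg^{<0}\to T_zZ$. This kernel is the Lie algebra of the stabilizer
of $z$ in the unipotent radical of $P^-$. It vanishes by Lemma \ref{l:shift} and Proposition \ref{p:key}. \qed

\ssec{Removing the strata}

We can now run the argument of \cite{Te}.

\begin{prop} \label{p:restrict}
If $(Z,\CL)$ is bounded and $\CE$ is small, then the restriction map $\RG(Z/G,\CE)\to\RG(Z^{ss}/G,\CE)$ is an isomorphism.
\end{prop}

\begin{proof}
It suffices to show, for each stratum $S\subset Z'$, that the cohomology of $\CE$ on $Z'/G$ with supports in $S/G$
vanishes. By Theorem \ref{t:strata}, $S$ is smooth and $S/G=Y/P$. Let $\CN$ be its normal bundle.

The local cohomology sheaf of $\CE$ along $S$ sits in a single degree on each component. It has an exhaustive
equivariant filtration, by order of pole, with subquotients
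$$\CF_j=\CE|_S\otimes\det\CN\otimes(\on{Sym}^j\CN^\vee)^\vee,\qquad j\geq0.$$
So it is enough to prove that $\RG(Y/P,\CF_j)=0$.

For $z\in F$ we have $\CN_z=(T_zZ)^{<0}/\fg^{<0}$. Its weights are negative, and their sum is $-\eta(z,\lambda)$.
As $\CE$ is small, all weights of $(\CF_j)_z$ are negative.

The sheaf $\pi_*\CO_Y$ has non-positive weights, with weight zero part $\CO_F$. By the graded Nakayama lemma,
$\pi_*\CF_j$ has only negative weights, and hence so does $H^*(Y,\CF_j)$. Let $N$ be the unipotent radical of $P$.
The weights of $k[N]$ are non-positive, so the Hochschild complex shows that $H^*(N,H^*(Y,\CF_j))$ has only negative
weights as well. Since $\lambda$ is central in $P/N$, this module has no $P/N$-cohomology. The Hochschild--Serre
spectral sequence gives the required vanishing.
\end{proof}

\section{Proof of the duality theorem}  \label{s:duality}

\ssec{Quotients by a torus}

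\sssec{}

Let $T$ act with finite stabilizers on a smooth connected variety $D$ that has a good quotient $\varpi:D\to\ol D$.
For an equivariant vector bundle $\CF$, set $\ol\CF:=(\varpi_*\CF)^T$. Let $\omega_{\ol D}$ be the canonical sheaf of
the normal variety $\ol D$. The next lemma is well known; we prove it because the stabilizers may be non-reduced.

\begin{lem} \label{l:torus}
The sheaf $\ol\CF$ is maximal Cohen--Macaulay or zero, and
$$\sHom(\ol\CF,\omega_{\ol D})\simeq\ol{\CF^\vee\otimes\omega_D}.$$
\end{lem}

\begin{proof}
Only finitely many stabilizers occur, so they all lie in $\Gamma=T[n]$ for some $n$. Factor $\varpi$ as
$$D\overset{q}\longrightarrow D'\overset{r}\longrightarrow\ol D,$$
where $D'$ is the coarse quotient by $\Gamma$. The map $q$ is finite and surjective.

We claim that $r$ is a torsor under the torus $T/\Gamma$. We may assume that $D$ is affine. All orbits are closed.
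So for each $x\in D$ and each character $\xi$ there are functions of weights $n\xi$ and $-n\xi$ that do not vanish at
$x$, and their product is invariant. Thus, locally on $\ol D$, there are homogeneous units of all weights $n\xi$.
This proves the claim.

The sheaf $q_*\CF$ is maximal Cohen--Macaulay. Its summand $(q_*\CF)^\Gamma$ equals $r^*\ol\CF$, which gives the first
assertion. An invariant volume form on $T/\Gamma$ identifies $\omega_{D'}$ with $r^*\omega_{\ol D}$. Duality for $q$
then gives
$$q_*(\CF^\vee\otimes\omega_D)\simeq\sHom(q_*\CF,r^*\omega_{\ol D}).$$
By naturality this isomorphism commutes with $T(k)$, and so it is $T$-equivariant, since $T$ is reduced. The
$\Gamma$-invariants of the right-hand side are $r^*\sHom(\ol\CF,\omega_{\ol D})$. Taking $T$-invariants, we obtain the
second assertion.
\end{proof}

\ssec{Proof of Theorem \ref{t:duality}}  \label{ss:end}

\sssec{Step 1}

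Embedding $X$ in a representation, we see that only finitely many subtori of $T$ occur as the maximal subtorus of a
stabilizer $T_x$, $x\in X$. Choose a character $\theta$ of $B$ that defines an ample line bundle on $G/B$ and is
non-trivial on each of the non-trivial subtori in this list.

Let $Z=X\times G/B$, and let $\CL$ be the pullback of this line bundle. Each $\Gamma(Z,\CL^n)$ is the tensor product of
$k[X]$ with a dual Weyl module. Hence both $(X,\CO_X)$ and $(Z,\CL)$ are bounded.

Let $\CF$ be the pullback of $\CE$ to $Z$, and put $e=\dim G/B$. We have $\RG(G/B,\CO)=k$ and
$\RG(G/B,\omega)=k[-e]$. By Lemma \ref{l:small} and Proposition \ref{p:restrict}, we obtain $R$-linear isomorphisms
\begin{equation} \label{e:restrict}
\begin{aligned}
\RG(X/G,\CE)&\simeq\RG(Z^{ss}/G,\CF),\\
\RG(X/G,\CE^\vee\otimes\omega_X)&\simeq\RG(Z^{ss}/G,\CF^\vee\otimes\omega_Z)[e].
\end{aligned}
\end{equation}
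If $Z^{ss}$ is empty, all these complexes vanish and we are done. Assume that it is not.

\sssec{Step 2}

Let $N$ be the unipotent radical of $B$, and let $(x,eB)$ be semistable. By Proposition \ref{p:key}, applied to
$(X,\CO_X)$, we have $N_x=1$. So the stabilizer $B_x$ embeds into $B/N=T$.

We claim that $B_x$ is finite. Otherwise it contains a non-trivial torus. After translating $x$ by an element of $B$,
we may assume that this torus lies in $T$. The maximal subtorus of $T_x$ then acts non-trivially on the fiber of
$\CL$, by the choice of $\theta$. This contradicts semistability.

\sssec{Step 3}

The good quotient
$$\ol D:=\on{Proj}\Bigl(\bigoplus_n\Gamma(Z,\CL^n)^G\Bigr)$$
of $Z^{ss}$ is projective over $\on{Spec}R$. By Step 2 it has dimension $d+e$.

Let $\widetilde Z\subset X\times G/N$ be the preimage of $Z^{ss}$. It is a $T$-torsor over $Z^{ss}$, and hence affine
over $\ol D$. By Step 2, all stabilizers of $G$ on $\widetilde Z$ are trivial. A reductive group acting on a smooth
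affine variety with trivial scheme-theoretic stabilizers makes it a torsor over the quotient \cite[Sect.~8]{BR}.
Thus $\widetilde Z$ is a $G$-torsor over a variety $D$, which is smooth and connected.

We obtain an isomorphism of stacks $Z^{ss}/G\simeq D/T$. Here $T$ acts on $D$ with finite stabilizers and good quotient
$\ol D$. The adjoint representations of $G$ and $T$ have trivial determinant, so $\omega_Z$ corresponds to
$\omega_D$. We regard $\CF$ as a $T$-equivariant bundle on $D$.

\sssec{Step 4}

Since $T$ is linearly reductive, $\RG(Z^{ss}/G,\CF)=\RG(\ol D,\ol\CF)$. This complex is bounded, with finitely
generated cohomology over $R$. By Lemma \ref{l:torus} and Grothendieck duality for $\ol D\to\on{Spec}R$,
$$\BD\bigl(\RG(\ol D,\ol\CF)\bigr)\simeq\RG\bigl(\ol D,\ol{\CF^\vee\otimes\omega_D}\bigr)[d+e]
\simeq\RG(Z^{ss}/G,\CF^\vee\otimes\omega_Z)[d+e].$$
Together with \eqref{e:restrict}, this proves the theorem. \qed

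\ssec{The Cohen--Macaulay property}  \label{ss:CM}

\sssec{}  \label{sss:acyclic}

In the setting of Theorem \ref{t:duality}, suppose that neither $\CE$ nor $\CE^\vee\otimes\omega_X$ has higher
cohomology on $X/G$, and that $M:=\Gamma(X,\CE)^G$ is non-zero. Then $\BD(M)$ is concentrated in degree $-d$.
By local duality, $M$ is Cohen--Macaulay of dimension $d$. It is torsion-free over the domain $R$, so $d=\dim R$.
Thus $M$ is maximal Cohen--Macaulay, and
$$\on{Hom}_R(M,\omega_R)\simeq\Gamma(X,\CE^\vee\otimes\omega_X)^G.$$

\sssec{Proof of Theorem \ref{t:tilting}}

Take $\CE=T(\chi)\otimes\CO_X$. Since $\omega_X=\det X^*\otimes\CO_X$, the sections of $\CE$ and of
$\CE^\vee\otimes\omega_X$ have good filtrations. By Sect.~\ref{sss:acyclic}, it remains to check that $\CE$ is small.

It suffices to consider a non-trivial dominant $\lambda$ in $T$. Its largest weight on $T(\chi)$ is
$\langle\chi,\lambda\rangle$, whereas
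$$\eta(x,\lambda)=\sum_j\max(\langle\beta_j,\lambda\rangle,0)-\langle2\rho,\lambda\rangle.$$
The sum is the maximum of $\lambda$ on the polytope of Sect.~\ref{sss:Sigma}. It is strictly larger than the value of
$\lambda$ at the interior point $\chi+2\rho$. \qed

\begin{rem}
The same computation shows that $\nabla(\chi)\otimes\CO_X$ is small. So Theorem \ref{t:duality} gives
$$H^{i-d}\bigl(\BD(M(\nabla(\chi)))\bigr)\simeq H^i\bigl(G,\nabla(\chi)^*\otimes\det X^*\otimes k[X]\bigr).$$
The right-hand side need not vanish for $i>0$. This accounts for the example in \cite[Appendix A]{RSV}.
\end{rem}

\sssec{Proof of Corollary \ref{c:character}}

Let $X=G^r$. The ring $k[X]$ has a good filtration, and a bi-invariant volume form trivializes $\omega_X$
equivariantly. At a point $x$ fixed by $\lambda$ we have $T_xX\simeq\fg^{\oplus r}$. Hence
$\eta(x,\lambda)=(r-1)\wt^-(\fg)$, which is positive for non-trivial $\lambda$ because $G$ is semisimple. So $\CO_X$
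is small, and Sect.~\ref{sss:acyclic} applies. \qed

\section{Finite algebras: proof of Theorem \ref{t:free}}  \label{s:free}

We may assume that $n\geq3$.

\ssec{The trace ring over the integers}

\sssec{}

Let $S$ be the polynomial ring over $\BZ$ in the entries of $n$ generic $n\times n$ matrices $x_1,\dots,x_n$. The group
scheme $G=SL_n$ acts by conjugation. Set
$$C:=S^G,\qquad\Lambda:=\on{Mat}_n(S)^G.$$
We use three known results.

\begin{enumerate}

\item The ring $C$ is finitely generated, and $\Lambda$ is a finite $C$-module \cite{Se}.

\item The $C$-algebra $\Lambda$ is generated by $x_1,\dots,x_n$ (\cite{Do}; see also \cite{DP}).

\item If all fibers of a closed subscheme of $\BP^r_\BZ$ have dimension $d-1$, then there are $d$ forms of one
positive degree that have no common zero on it (\cite[Theorem 1.2]{CMPT}, \cite[Theorem 8.1]{GLL}; see also \cite{BE}).

\end{enumerate}

\begin{lem} \label{l:trace}
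There is a ring homomorphism $C_0=\BZ[t_1,\dots,t_d]\to C$ such that $\Lambda$ is a free $C_0$-module of finite rank.
\end{lem}

Over a field of characteristic $0$ the corresponding statement is the main theorem of \cite{V1}.

\begin{proof}
Let $k=\ol{\mathbb{F}}_p$. The module $S\otimes k$ has a good filtration \cite{Do}, and $\on{Mat}_n(k)$ is tilting.
Let $W$ be a graded piece of $S$ or of $\on{Mat}_n(S)$. The group $H^1(G,W)$ is finitely generated
\cite[II.B.5]{Ja}, and $H^1(G,W)/p$ embeds into $H^1(G,W/p)=0$. So $H^1(G,W)$ has no $p$-torsion. It follows that
the formation of $C$ and $\Lambda$ commutes with base change to $k$.

On $X=\on{Mat}_n(k)^{\oplus n}$ we have $\eta(x,\lambda)=(n-1)\wt^+(\fg)$, while the weights of $\lambda$ on
$\on{Mat}_n(k)$ are at most $\wt^+(\fg)$. So $\CO_X$ and $\on{Mat}_n(k)\otimes\CO_X$ are small. By
Sect.~\ref{sss:acyclic}, the ring $C\otimes k$ has dimension $d=n^3-n^2+1$, and $\Lambda\otimes k$ is a maximal
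Cohen--Macaulay module over it.

The ring $C\otimes\mathbb{Q}$ has the same Hilbert function as $C\otimes k$. Hence all fibers of $\on{Proj}C$ over
$\BZ$ have dimension $d-1$. Apply (3) to a Veronese subring generated in degree one. We obtain homogeneous
elements $t_1,\dots,t_d\in C$ of positive degree such that $C$, and hence $\Lambda$, is finite over
$C_0=\BZ[t_1,\dots,t_d]$.

For every $p$ the module $\Lambda\otimes k$ is free over $C_0\otimes k$, by the Cohen--Macaulay property. Also
$\Lambda$ is flat over $\BZ$, and every maximal ideal of $C_0$ contains a prime number. By the fiberwise criterion of
flatness, $\Lambda$ is projective over $C_0$. Being graded, it is free.
\end{proof}

\ssec{End of the proof}

\sssec{}

Let $N(n)$ be the rank in Lemma \ref{l:trace}. Let $a_1,\dots,a_n$ generate $A$ as a $K$-module, and let
$\epsilon:K^n\to A$ be the corresponding surjection. Lift left multiplication by $a_i$ to a matrix
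$b_i\in\on{Mat}_n(K)$, and let $A'$ be the $K$-subalgebra generated by the $b_i$.

The algebra $A'$ preserves $\ker\epsilon$, and so maps to $\on{End}_K(A)$. Its image is the algebra of left
multiplications. Thus $A$ is a quotient of $A'$.

\sssec{}

The substitution $x_i\mapsto b_i$ defines a homomorphism $S\to K$, and hence a homomorphism of $K$-algebras
$$\Lambda\underset{C_0}\otimes K\to\on{Mat}_n(K).$$
It sends $C$ to scalars, so by (2) its image is $A'$. By Lemma \ref{l:trace}, its source is free of rank $N(n)$
over $K$. \qed

\end{document}
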